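\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cQ{\mathcal Q}
\def\1{{\bf 1}}
\def\mes{\operatorname{mes}}
\def\pmod #1{\ ({\rm{mod}}\ #1)}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\begin{document}
\title{Roth's theorem with eight cubes of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Roth's theorem, cubes of primes, restriction estimate, transference principle, smooth numbers, Gowers norms}
\subjclass[2020]{Primary 11P32; Secondary 11B30, 11D75, 11P55}

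\begin{abstract}
We prove that, for any non-zero integers $c_1,\dots,c_8$ with sum zero, every set of primes of positive relative density contains distinct primes with $c_1p_1^3+\dots+c_8p_8^3=0$. We also prove that an indefinite irrational diagonal cubic form in eight variables takes a dense set of values at prime arguments. Both results were previously known for nine variables. They follow from an inverse theorem for Hua's inequality with arbitrary bounded coefficients, which we obtain by controlling the eighth moment by a Gowers norm and transferring the problem to the smooth numbers.
\end{abstract}
\maketitle

\section{Introduction}

Roth's theorem asserts that every set of integers of positive upper density contains non-trivial three-term arithmetic progressions. In 2005, Green \cite{Gr05} introduced a transference principle and proved the same for sets of positive relative density in the primes.

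The transference principle has since been extended to the diagonal equations
\begin{equation}\label{diag}
c_1x_1^k+\dots+c_sx_s^k=0,\qquad c_1+\dots+c_s=0,
\end{equation}
with non-zero integer coefficients. Browning and Prendiville \cite{BP17} solved \eqref{diag} in dense sets of integers when $k=2$ and $s\geq5$. Chow \cite{Ch18} treated dense sets of primes for every $k$. For cubes he needed $s\geq9$, and he reached $s\geq7$ on Hooley's Riemann hypothesis. To our knowledge, nine has remained the best unconditional value. By working with smooth numbers, Chow, Lindqvist and Prendiville \cite{CLP21} proved partition regularity for cubes in eight variables, but a set of large primes contains no smooth numbers.

In this paper we settle the case of eight cubes.

\begin{theorem}\label{main}
Let $c_1,\dots,c_8$ be non-zero integers with sum zero, let $\delta>0$, and let $P$ be sufficiently large. If $\cA$ is a set of at least $\delta P/\log P$ primes not exceeding $P$, then the equation
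$$
c_1p_1^3+\dots+c_8p_8^3=0
$$
has $\gg_{\delta,c_1,\dots,c_8}P^5/\log^8P$ solutions in distinct $p_1,\dots,p_8\in\cA$.
\end{theorem}

Here $P^5/\log^8P$ is the expected order of magnitude.

The number nine also appears in an older problem. In 1963, Schwarz \cite{Sc63} showed that an indefinite irrational diagonal cubic form in nine variables takes a dense set of values at prime arguments, and Vaughan \cite{Va74} made this quantitative. Kumchev \cite{Ku00} treated eight variables when one of them may have up to six prime factors (see also \cite{BK01}). We can take all eight variables to be prime.

\begin{theorem}\label{ineq}
Let $\lambda_1,\dots,\lambda_8$ be non-zero real numbers, not all of the same sign, with $\lambda_1/\lambda_2$ irrational. For any $\gamma\in\R$ and $\epsilon>0$, the inequality
$$
|\lambda_1p_1^3+\dots+\lambda_8p_8^3-\gamma|<\epsilon
$$
has infinitely many solutions in primes.
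\end{theorem}

The two problems share one obstacle. Hua's inequality bounds the eighth moment of a cubic exponential sum of length $P$ by $P^{5+\epsilon}$, and the main term in a problem with eight variables has order $P^5$. Vaughan \cite{Va86} overcame this for the classical Weyl sum, using the fact that most integers have a prime factor of convenient size. In Theorem \ref{main} the coefficients are supported on primes and are otherwise unknown. Our main estimate allows arbitrary coefficients.

\begin{theorem}\label{inverse}
Let $0<a<1$ and $F(\alpha)=\sum_{1\leq x\leq P}u(x)e^{2\pi i\alpha x^3}$, where $|u(x)|\leq1$. Then for every $\delta>0$,
$$
\int_{\{\alpha\in[0,1):\,|F(\alpha)|\leq\delta P\}}|F(\alpha)|^8\,d\alpha\ll_a\big(\delta+\exp(-\log^aP)\big)P^5.
$$
\end{theorem}

In particular, the eighth moment can have order $P^5$ only if $\sup|F|\gg P$. This is enough to replace the restriction estimate at an exponent below $8$ which the transference principle normally asks for.

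To prove Theorem \ref{inverse}, we first show that the eighth moment is controlled by the Gowers $U^4$ norm of $u$. We then use a transference argument in the reverse direction, passing from an arbitrary bounded function to a Gowers uniform weight on the smooth numbers. There Wooley's sixth moment estimate \cite{Wo00} gives a power saving, as was observed in \cite{CLP21}.

The idea of obtaining Gowers norm control by averaging over the many factorizations of an auxiliary modulus is from two recent papers. Green and Peluse \cite{GP26} used it for sums of four squares of primes. Ding, Li, Liu, Sun and Zhao \cite{DLLSZ26} used it in one of their two proofs that every large even integer is a sum of eight cubes of primes. In those arguments the Gowers norm controls a thin family of solutions. We combine the averaging with the positivity in Weyl differencing, and this controls the whole eighth moment. For the diagonal terms we use many primes at which $x^3-y^3$ splits, an idea close to the combinatorial large sieve of Croot, Mao, Pohoata, Sheffer and Yip \cite{CMPSY26}.

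\begin{Rem}
In \cite[Theorem 1.2]{DLLSZ26} one may discard any set of at most $P/\log^{1500}P$ primes, whereas in Theorem \ref{main} most primes may be absent. The estimates with diminishing ranges in \cite{DLLSZ26} may well give another route to Theorem \ref{ineq}, but they depend on bounds for exponential sums over all primes. Our method gives neither a power saving in Theorem \ref{inverse} nor a result for seven variables.
\end{Rem}

\section{Notation}

Throughout, $P$ is a large integer and $L=\log P$. We use the following notation.
\begin{itemize}
\item $\T=\R/\Z$, $e(t)=e^{2\pi it}$, $\|t\|=\min_{n\in\Z}|t-n|$ and $[N]=\{1,\dots,N\}$;
\item $\E$ denotes an average over a finite set, and $p$ denotes a prime;
\item $\phi$ is Euler's function, and $\tau,\tau_3$ are the usual divisor functions;
\item an integer is $y$-smooth if it has no prime factor exceeding $y$;
\item $\widehat f(\alpha)=\sum_nf(n)e(n\alpha)$ for finitely supported $f:\Z\to\C$;
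\item $\mes$ is Lebesgue measure on $\T$, and $m$ is the measure $dm=P^3d\alpha$.
\end{itemize}
We call a quantity \emph{negligible} if it is $O_a(\exp(-L^a))$ for every $a<1$, uniformly in the functions under consideration. This property is preserved by taking fixed positive powers and by multiplying by $L^{O(1)}$.

Functions on $[P]$ are extended by zero to $\Z$, and $\1$ is the indicator function of $[P]$. For $u,v:[P]\to\C$ we put
$$
S_u(\alpha)=\frac1P\sum_xu(x)e(\alpha x^3),\qquad
\|u\|_*=\Big(\int_\T|S_u|^8dm\Big)^{1/8},
$$
and $\langle u,v\rangle=P^{-1}\sum_xu(x)\overline{v(x)}$. We write $S=S_{\1}$. By orthogonality, $\|u\|_*\leq\|\1\|_*$ whenever $|u|\leq1$.

With $\cC$ denoting complex conjugation, the Gowers $U^4$ norm is given by
$$
\|u\|_U^{16}=P^{-5}\sum_{x\in\Z}\sum_{h\in\Z^4}\prod_{\omega\in\{0,1\}^4}\cC^{|\omega|}u(x+\omega\cdot h).
$$

\begin{Def}
A \emph{dual function} is a function on $[P]$ of the form
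$$
\Psi(x)=P^{-4}\sum_{h\in\Z^4}\prod_{\omega\in\{0,1\}^4\setminus\{0\}}f_\omega(x+\omega\cdot h),
$$
where $f_\omega:[P]\to\C$ and $|f_\omega|\leq1$. We put $\|u\|_\cD=\sup_\Psi|\langle u,\Psi\rangle|$.
\end{Def}

Clearly $|\Psi|\leq1$, and $\|u\|_U^{16}\leq\|u\|_\cD$ if $|u|\leq1$. We also have
\begin{equation}\label{product}
\|u\Psi\|_\cD\leq16\|u\|_\cD
\end{equation}
for every $u$ and every dual function $\Psi$. Indeed, as in \cite[Section 6]{GT08}, substitute $h'=h+k$ in a product $\Psi\Psi'$. This writes it as $P^{-4}\sum_k\Psi_k$, where $k\in(-P,P)^4$ and $\Psi_k$ is the dual function built from the functions $f_\omega(\cdot)f'_\omega(\cdot+\omega\cdot k)$.

\section{Outline}

In this section we state four propositions and deduce Theorems \ref{inverse} and \ref{main} from them. The first describes what can be done directly for large values and for smooth numbers. Put $\delta_0=P^{-1/8+10^{-5}}$.

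\begin{proposition}\label{large}
Let $u:[P]\to\C$ with $|u|\leq1$.
\begin{enumerate}[(i)]
\item For $\delta_0\leq\delta\leq1$ we have $m\{|S_u|\geq\delta\}\ll\delta^{-13/2}$. Consequently
\begin{equation}\label{seventh}
\int_{|S_u|\geq\delta_0}|S_u|^7dm\ll1.
\end{equation}
\item There is an absolute constant $\eta>0$ such that, if $u$ is supported on $P^\eta$-smooth numbers, then
$$
\int_{|S_u|\leq P^{-1/20}}|S_u|^8dm\ll P^{-8\cdot10^{-5}}.
$$
\end{enumerate}
\end{proposition}

\begin{proposition}\label{control}
Let $0<a<b<1$. If $u:[P]\to\C$ satisfies $|u|\leq1$ and $\|u\|_\cD\leq\exp(-L^b)$, then $\|u\|_*\ll_{a,b}\exp(-L^a)$.
\end{proposition}

After rescaling, this shows that $\|v\|_*$ is negligible whenever $|v|\leq L^{O(1)}$ and $\|v\|_\cD$ is negligible.

\begin{proposition}\label{weight}
For each fixed $\eta>0$ there are $\kappa>0$ and a function $\nu:[P]\to[0,\infty)$, supported on $P^\eta$-smooth numbers, such that $\nu\leq L^{O(1)}$ and $\|\nu-\1\|_\cD\ll P^{-\kappa}$.
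\end{proposition}

\begin{proof}[Proof of Theorem \ref{inverse}]
Let $E_u=\{\alpha\in\T:|S_u(\alpha)|\leq P^{-1/10}\}$. By \eqref{seventh}, the set where $P^{-1/10}<|S_u|\leq\delta$ contributes $O(\delta)$ to $\int|S_u|^8dm$. So it suffices to prove that
$$
I_u=\int_{E_u}|S_u|^8dm
$$
is negligible. Take $\eta$ from Proposition \ref{large} and $\nu$ from Proposition \ref{weight}. Put $\xi=\nu-\1$ and $K=1+\max\nu\leq L^{O(1)}$.

\medskip\noindent\emph{Step 1: the case $u=\1$.}
At a point of $E_{\1}$, either $|S_\nu|\leq P^{-1/20}$ or $|S|\leq|S_\xi|$. Hence
$$
|S|\leq|S_\xi|+|S_\nu|\1_{|S_\nu|\leq P^{-1/20}}\qquad\text{on }E_{\1}.
$$
We apply Proposition \ref{control} to $\xi/K$ and Proposition \ref{large} (ii) to $\nu/K$, and find that $I_{\1}$ is negligible. With \eqref{seventh} this also recovers Vaughan's bound
\begin{equation}\label{hua}
\|v\|_*\leq\|\1\|_*\ll1\qquad(|v|\leq1).
\end{equation}

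\medskip\noindent\emph{Step 2: a bounded test function.}
For $x\in[P]$, define
$$
G_u(x)=\int_{E_u}|S_u(\alpha)|^6S_u(\alpha)e(-\alpha x^3)\,dm.
$$
For any $v:[P]\to\C$ we have
\begin{equation}\label{pairing}
\langle v,G_u\rangle=\int_{E_u}|S_u|^6\,\overline{S_u}\,S_v\,dm,
\qquad\text{so}\qquad|\langle v,G_u\rangle|\leq I_u^{7/8}\|v\|_*.
\end{equation}
Taking $u=\1$ and $v$ equal to the phase of $G_{\1}$, we see from Step 1 that $P^{-1}\sum_x|G_{\1}(x)|$ is negligible.

By \eqref{seventh}, extending the integral defining $G_u(x)$ to all of $\T$ changes it by $O(1)$. The extended integral is $P^{-4}$ times a weighted count of the solutions of
$$
x_1^3+x_2^3+x_3^3+x_4^3-x_5^3-x_6^3-x_7^3=x^3,
$$
so its modulus is largest when $u=\1$. Therefore $|G_u(x)|\leq C+|G_{\1}(x)|$ for an absolute constant $C$. Truncating $G_u$ at height $C$, we obtain a function $g$ such that
\begin{equation}\label{trunc}
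|g|\leq C\qquad\text{and}\qquad P^{-1}\sum_x|G_u(x)-g(x)|\ \text{ is negligible}.
\end{equation}
By \eqref{hua}, \eqref{pairing}, \eqref{trunc} and Proposition \ref{control}, it has the following property:
\begin{equation}\label{anti}
\text{$\langle v,g\rangle$ is negligible if $|v|\leq L^{O(1)}$ and $\|v\|_\cD$ is negligible.}
\end{equation}

\medskip\noindent\emph{Step 3: $g$ is small on the smooth numbers.}
Choose $v$ with $|v|=\nu/K$ and $\langle v,g\rangle=\langle\nu,|g|\rangle/K$. In the integral in \eqref{pairing}, the set where $|S_v|\leq P^{-1/20}$ contributes $O(P^{-10^{-5}})$, by H\"older's inequality, \eqref{hua} and Proposition \ref{large} (ii). The rest of $E_u$ has $m$-measure $O(P^{13/40})$ by Proposition \ref{large} (i), and the integrand there is at most $P^{-7/10}$ in modulus. In view of \eqref{trunc}, $\langle\nu,|g|\rangle$ is negligible.

\medskip\noindent\emph{Step 4: transference.}
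Let $\Psi$ be a dual function. By \eqref{product}, we may apply \eqref{anti} to $v=\xi\Psi$. Since $\xi$ is real, $|\langle\xi g,\Psi\rangle|=|\langle\xi\Psi,g\rangle|$ is negligible, uniformly in $\Psi$. Thus $\|\xi g\|_\cD$ is negligible, and a second application of \eqref{anti} shows that $\langle\xi g,g\rangle$ is negligible. By Step 3,
$$
\langle g,g\rangle=\langle\nu,|g|^2\rangle-\langle\xi g,g\rangle\leq C\langle\nu,|g|\rangle+|\langle\xi g,g\rangle|
$$
is negligible. Finally $I_u=\langle u,G_u\rangle$, which is negligible by \eqref{trunc} and the Cauchy--Schwarz inequality.
\end{proof}

We next define the majorant for Theorem \ref{main}. Fix $w\geq1000$, and let
$$
W=\prod_{p\leq w}p,\qquad N=\lfloor P^3/(3W)\rfloor.
$$
Let $b\in[W]$ with $(b,W)=1$. If $p\equiv b\pmod W$ and $W<p\leq P$, then $n_p=(p^3-b^3)/(3W)$ is an integer in $[N]$. For these primes put
\begin{equation}\label{defmu}
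\mu(n_p)=\frac{\phi(W)}{WN}\,p^2\log p,
\end{equation}
and let $\mu$ vanish elsewhere. Note that $\mu\leq P^2L/N$.

\begin{proposition}\label{majorant}
Let $0<\epsilon\leq2$, and let $P$ be sufficiently large in terms of $w$ and $\epsilon$.
\begin{enumerate}[(i)]
\item We have $\sum_n\mu(n)\leq2$ and $\sup_\alpha|\widehat\mu(\alpha)-N^{-1}\widehat{\1}_{[N]}(\alpha)|\leq2w^{-1/3}$.
\item If $|f|\leq\mu$, then, with absolute implied constants,
$$
\int_{|\widehat f|\leq\epsilon}|\widehat f(\alpha)|^8d\alpha\ll\frac\epsilon N
\qquad\text{and}\qquad
\int_\T|\widehat f(\alpha)|^8d\alpha\ll\frac1N.
$$
\end{enumerate}
\end{proposition}

We shall also use the counting form of Roth's theorem \cite{FGR88}. It states that, if $c_1,\dots,c_8$ are non-zero integers with sum zero and $N$ is large, then any set of at least $\rho N$ integers in $[-N,2N]$ contains $\gg_{\rho,c_1,\dots,c_8}N^7$ solutions of $\sum c_in_i=0$.

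\begin{proof}[Proof of Theorem \ref{main}]
We follow Green's argument \cite{Gr05}. We will choose $\epsilon\in(0,1/2)$ in terms of $\delta$ and the $c_i$, and then $w$ in terms of $\epsilon$.

At least $\delta P/(2L)$ elements of $\cA$ exceed $\delta P/4$. By the pigeonhole principle we can choose $b$ so that the restriction $f$ of $\mu$ to the points $n_p$ with $p\in\cA$ satisfies $\sum_nf(n)\geq\delta_1$, where $\delta_1\gg\delta^3$ is independent of $w$.

Let $\Gamma=\{\alpha:|\widehat f(\alpha)|>\epsilon\}$, and let $\theta_1,\dots,\theta_R$ be a maximal $N^{-1}$-spaced subset of $\Gamma$. The derivative of $\widehat f$ is at most $4\pi N$ in modulus, so $|\widehat f|\geq\epsilon/2$ within $\epsilon/(30N)$ of each $\theta_r$. Proposition \ref{majorant} (ii) then gives $R\ll\epsilon^{-9}$. By the pigeonhole principle, the Bohr set
$$
\cB=\{n\in\Z:|n|\leq\epsilon N,\ \|n\theta_r\|\leq\epsilon\text{ for all }r\}
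$$
has $|\cB|\gg_\epsilon N$. Moreover $\|n\alpha\|\leq2\epsilon$ for $n\in\cB$ and $\alpha\in\Gamma$.

Put $\sigma=\1_\cB/|\cB|$ and $h=f*\sigma*\sigma$. By Proposition \ref{majorant} (i) and Parseval's identity,
$$
0\leq h\leq\mu*\sigma*\sigma\leq\frac1N+\frac{2w^{-1/3}}{|\cB|}\leq\frac2N,
$$
if $w$ is large enough. As $h$ is supported on $[-N,2N]$ and has sum at least $\delta_1$, we have $h(n)\geq\delta_1/(8N)$ for at least $\delta_1N/4$ values of $n$. Write
$$
J(h)=\sum_{c_1n_1+\dots+c_8n_8=0}\ \prod_{i=1}^8h(n_i)=\int_\T\prod_{i=1}^8\widehat h(c_i\alpha)\,d\alpha.
$$
The counting form of Roth's theorem gives $J(h)\geq\delta_2/N$, where $\delta_2>0$ depends only on $\delta$ and the $c_i$.

We have $|\widehat h|\leq|\widehat f|$ on $\T$, and $|\widehat f-\widehat h|\ll\epsilon|\widehat f|$ on $\Gamma$. Hence Proposition \ref{majorant} (ii) gives $\int_\T|\widehat f-\widehat h|^8d\alpha\ll\epsilon/N$. By telescoping and H\"older's inequality,
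$$
|J(f)-J(h)|\ll\epsilon^{1/8}/N.
$$
So $J(f)\geq\delta_2/(2N)$ for a suitable $\epsilon$.

Since $\sum c_i=0$, the equation $\sum c_in_{p_i}=0$ is equivalent to $\sum c_ip_i^3=0$. Each solution contributes at most $(P^2L/N)^8$ to $J(f)$, so there are $\gg N^7P^{-16}L^{-8}\gg P^5L^{-8}$ solutions in $\cA$. By H\"older's inequality and Hua's lemma \cite[Lemma 2.5]{Va97}, the number with two equal variables is $\ll P\int_\T|PS(\alpha)|^6d\alpha\ll P^{9/2+o(1)}$. The theorem follows.
\end{proof}

We prove Proposition \ref{large} in Section \ref{SecLarge}. Section \ref{SecFourth} contains a fourth moment estimate, which is used in Section \ref{SecGowers} to prove Proposition \ref{control}. Propositions \ref{weight} and \ref{majorant} are proved in Sections \ref{SecWeight} and \ref{SecMajorant}, and Theorem \ref{ineq} in Section \ref{SecIneq}.

\section{Large value estimates}\label{SecLarge}

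The following lemma is a form of Bourgain's argument \cite{Bo89}. As in \cite{Ch18} and \cite[Section 4]{SDP}, we will use it twice, first with a majorant on the integers and then with a majorant on the primes.

\begin{lemma}\label{bourgain}
Let $K\geq1$, let $N$ be large in terms of $K$, and let $N^{-1/13}\leq\delta\leq2$. Let $f,\mu$ be finitely supported functions on $\Z$ with $|f|\leq\mu$ and $\sum_n\mu(n)\leq2$. Suppose that whenever $|\widehat\mu(\alpha)|\geq\delta^2/4$, there are integers $a$ and $q\geq1$ with
\begin{equation}\label{hyp}
|\widehat\mu(\alpha)|^3\leq\frac{K}{q(1+N\|\alpha-a/q\|)}.
\end{equation}
Then $\mes\{|\widehat f|\geq\delta\}\ll_K\delta^{-13/2}N^{-1}$.
\end{lemma}

\begin{proof}
Let $\theta_1,\dots,\theta_R$ be a maximal $N^{-1}$-spaced subset of $\{|\widehat f|\geq\delta\}$. It is enough to show that $R\ll_K\delta^{-13/2}$. For suitable $\zeta_r$ of modulus $1$,
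$$
\delta^2R^2\leq\Big(\sum_n\mu(n)\Big|\sum_r\zeta_re(n\theta_r)\Big|\Big)^2\leq2\sum_{r,s}|\widehat\mu(\theta_r-\theta_s)|.
$$
Let $\sum'$ run over the pairs with $|\widehat\mu(\theta_r-\theta_s)|\geq\delta^2/4$. Discarding the other pairs and applying H\"older's inequality, we get
$$
\sum{}'|\widehat\mu(\theta_r-\theta_s)|^3\geq\delta^6R^2/64.
$$
For each of these pairs take $a,q$ from \eqref{hyp}, and let $T$ be the power of two with $T\leq1+N\|\theta_r-\theta_s-a/q\|<2T$. Then $q,T\leq H$, where $H=64K\delta^{-6}$.

Put $X=\lfloor N/(4T)\rfloor$. The kernel $X^{-1}\sum_{|n|<X}(1-|n|/X)e(n\theta)$ is non-negative, and it is $\gg1$ when $\|\theta\|\leq2T/N$. We sum it at $\theta=\theta_r-\theta_s-a/q$ over all $r,s$, $a\bmod q$, $q\leq H$ and $T\leq H$, with weight $1/(qT)$. This gives
\begin{equation}\label{afterfejer}
\delta^6R^2\ll_K\frac{\log2H}N\sum_{|n|\leq N}\tau(n;H)|\Theta(n)|^2,
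\end{equation}
where $\Theta(n)=\sum_re(n\theta_r)$ and $\tau(n;H)=\#\{q\leq H:q\mid n\}$. The term $n=0$ can be absorbed into the left side, since $\delta^{12}N\geq N^{1/13}$. For the other terms we use
$$
\sum_{0<|n|\leq N}\tau(n;H)^{20}\leq2N\sum_{l\leq H^{20}}\frac{\tau(l)^{20}}l\ll N(\log2H)^{O(1)},
$$
the trivial bound $|\Theta|^2\leq R^{1/10}|\Theta|^{19/10}$, and the large sieve inequality $\sum_{|n|\leq N}|\Theta(n)|^2\ll NR$. By H\"older's inequality, \eqref{afterfejer} becomes
$$
\delta^6R^2\ll_KR^{21/20}(\log2H)^{O(1)}.
$$
The claim follows because $120/19<13/2$.
\end{proof}

Part (i) of Proposition \ref{large} is essentially contained in \cite{HH18}, and part (ii) is the argument of \cite{CLP21} for smooth cubes.

\begin{proof}[Proof of Proposition \ref{large}]
We apply Lemma \ref{bourgain} with $N=P^3$, $\widehat f=S_u$ and $\widehat\mu=S$. Suppose that $|S(\alpha)|\geq\delta_0^2/4$, and choose coprime $a,q$ with $q\leq6P^2$ and $|q\alpha-a|\leq(6P^2)^{-1}$. If $q>P$, then Weyl's inequality gives $S(\alpha)\ll P^{-1/4+o(1)}$, which is impossible. So $q\leq P$, and by \cite[Lemma 2.8, Theorems 4.1 and 4.2]{Va97},
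$$
S(\alpha)\ll\big(q(1+P^3|\alpha-a/q|)\big)^{-1/3}+P^{-1/2+o(1)}.
$$
The last term can be absorbed into the left side, so \eqref{hyp} holds. This proves the first assertion of (i), and \eqref{seventh} follows by dyadic summation.

By Wooley's theorem \cite{Wo00}, for some $\eta>0$ the equation
$$
x_1^3+x_2^3+x_3^3=x_4^3+x_5^3+x_6^3
$$
has $O(P^{13/4-10^{-4}})$ solutions in $P^\eta$-smooth numbers $x_i\in[P]$. (Any exponent above $3.24942$ is admissible.) For $u$ as in (ii), orthogonality therefore gives $\int_\T|S_u|^6dm\ll P^{1/4-10^{-4}}$. Splitting at $|S_u|=\delta_0$ and using \eqref{seventh}, we obtain
$$
\int_{|S_u|\leq P^{-1/20}}|S_u|^8dm\ll\delta_0^2P^{1/4-10^{-4}}+P^{-1/20}\ll P^{-8\cdot10^{-5}}.\qedhere
$$
\end{proof}

\section{The fourth moment}\label{SecFourth}

By a theorem of Hooley \cite{Ho80} and the divisor bound, the equation $x_1^3+x_2^3=x_3^3+x_4^3$ has $O(P^{7/4})$ solutions in $[P]$ with $\{x_1,x_2\}\neq\{x_3,x_4\}$. In particular,
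\begin{equation}\label{fourthtotal}
\int_\T|S_u(\alpha)|^4d\alpha\ll P^{-2}\qquad(|u|\leq1).
\end{equation}
We will show that very little of this integral comes from large values. We begin with a local inequality.

\begin{lemma}\label{local}
Let $Q$ be a product of distinct primes $p\equiv1\pmod3$, and put $C_Q=\prod_{p\mid Q}(1+2p^{-1/2}+9p^{-1})$. For any $v:\Z/Q\Z\to\C$,
$$
\sum_{j\bmod Q}\big|\E_{y\bmod Q}\,v(y)e(jy^3/Q)\big|^4\leq C_Q\big(\E_{y\bmod Q}|v(y)|^2\big)^2.
$$
\end{lemma}

\begin{proof}
When $Q=p$, the left side equals
$$
p^{-3}\sum_{t\bmod p}\Big|\sum_{y^3+z^3\equiv t}v(y)v(z)\Big|^2.
$$
For $t\neq0$ the inner sum has at most $p+2\sqrt p$ terms, by Hasse's bound. For $t=0$ it is at most $3\sum|v|^2$ in modulus. By the Cauchy--Schwarz inequality, the total is at most $p^{-3}(p+2\sqrt p+9)(\sum|v|^2)^2$, as required.

Now suppose that the lemma holds for coprime $Q_1,Q_2$, and let $T_1,T_2$ be the corresponding transforms. By the Chinese remainder theorem, the transform for $Q_1Q_2$ is $T_1T_2$. Minkowski's inequality gives
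\begin{align*}
\sum_{j_1,j_2}|T_1T_2v|^4&\leq C_{Q_1}\sum_{j_2}\big(\E_{y_1}|T_2v(y_1,j_2)|^2\big)^2\\
&\leq C_{Q_1}\Big(\E_{y_1}\Big(\sum_{j_2}|T_2v(y_1,j_2)|^4\Big)^{1/2}\Big)^2
\leq C_{Q_1}C_{Q_2}\big(\E|v|^2\big)^2.
\end{align*}
The lemma follows by induction.
\end{proof}

\begin{lemma}\label{fourth}
There is an absolute constant $\kappa_0>0$ such that, for $u:[P]\to\C$ with $|u|\leq1$,
$$
\int_{|S_u|\geq P^{-1/3}}|S_u(\alpha)|^4d\alpha\ll P^{-2}\exp(-\kappa_0L/\log L).
$$
\end{lemma}

\begin{proof}
Let $Q$ be the product of the primes $p\equiv1\pmod3$ with $100<p\leq L/10$. Then $Q\leq P^{1/10}$ and $\log\tau(Q)\gg L/\log L$. All congruences in this proof are modulo $Q$. Let $\rho(y)$ be the number of $z\bmod Q$ with $z^3\equiv y^3$, and put
$$
v_\alpha(y)=\frac Q{P\rho(y)}\sum_{x^3\equiv y^3}u(x)e(\alpha x^3).
$$
Then $S_u(\alpha+j/Q)=\E_y\,v_\alpha(y)e(jy^3/Q)$. Define
$$
\Phi(\alpha)=\E_y|v_\alpha(y)|^2=\frac Q{P^2}\sum_{x_1^3\equiv x_2^3}\frac{u(x_1)\overline{u(x_2)}}{\rho(x_1)}e\big(\alpha(x_1^3-x_2^3)\big),
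$$
and let $\Phi_1$ be the part of this sum with $x_1\neq x_2$. Thus $|\Phi-\Phi_1|\leq Q/P$.

Let $E=\{|S_u|\geq P^{-1/3}\}$. If $\alpha+j/Q\in E$ for some $j$, then $\Phi(\alpha)\geq P^{-2/3}$ by the Cauchy--Schwarz inequality, and so $\Phi(\alpha)\leq2|\Phi_1(\alpha)|$. Hence Lemma \ref{local} gives
$$
\int_E|S_u|^4d\alpha=\frac1Q\int_\T\sum_{j\bmod Q}(\1_E|S_u|^4)\Big(\alpha+\frac jQ\Big)d\alpha
\leq\frac{4C_Q}Q\int_\T|\Phi_1|^2d\alpha.
$$
By orthogonality and Hooley's bound,
$$
\int_\T|\Phi_1|^2d\alpha\ll\frac{Q^2}{P^4}\bigg(\sum_{\substack{x_1,x_2\in[P]\\x_1^3\equiv x_2^3}}\frac1{\rho(x_1)^2}+P^{7/4}\bigg).
$$
The sum here is at most $(2P/Q)^2\sum_{y\bmod Q}\rho(y)^{-1}$, and $\sum_y\rho(y)^{-1}$ is the number of cubes modulo $Q$, namely $\prod_{p\mid Q}(p+2)/3$. Since $C_Q\leq Q$, we conclude that
$$
P^2\int_E|S_u|^4d\alpha\ll\prod_{p\mid Q}\Big(1+\frac2{\sqrt p}+\frac9p\Big)\frac{p+2}{3p}+Q^2P^{-1/4}.
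$$
Each factor in the product is less than $1/2$. So the right side is at most $\tau(Q)^{-1}+P^{-1/20}$.
\end{proof}

\section{Gowers norm estimates}\label{SecGowers}

In this section we prove Proposition \ref{control}. Let $u:[P]\to\C$ with $|u|\leq1$, and let $D\leq P$ be a product of distinct odd primes $p\equiv2\pmod3$. For $d\mid D$ write $d^*=D/d$. For integers $r,s,z$ we define
$$
\Delta_d(r,s,z)=u(x)\overline{u(x+dr)}\,\overline{u(x+d^*s)}u(x+dr+d^*s)
$$
if $z=2x+dr+d^*s$ with $x\in\Z$, and $\Delta_d(r,s,z)=0$ otherwise. On the support of $\Delta_d$ we have
\begin{equation}\label{support}
|r|<P/d,\qquad|s|<P/d^*,\qquad2\leq z\leq2P.
\end{equation}
The next lemma says that the functions $\Delta_d$ are almost orthogonal when $u$ is uniform.

\begin{lemma}\label{neumann}
If $d,d_1$ are distinct divisors of $D$, then
$$
\sum_{r,s,z}\Delta_d(r,s,z)\overline{\Delta_{d_1}(r,s,z)}\ll DP^3\|u\|_U.
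$$
\end{lemma}

\begin{proof}
Substitute $z=2x+dr+d^*s$. The four arguments of $u$ in $\Delta_{d_1}$ become
$$
x+\frac{d\pm d_1}2\,r+\frac{d^*\pm d_1^*}2\,s,
$$
and the coefficients are integers because $D$ is odd. Put
$$
l=(l_1,l_2,l_3,l_4)=\Big(d,\frac{d+d_1}2,\frac{d-d_1}2,d^*\Big),
$$
so that $0<|l_i|\leq D$. Grouping the factors by the coefficient of $r$, we can write the sum as
$$
\sum_{x,r,s}u(x)g_1(x+l_1r,s)g_2(x+l_2r,s)g_3(x+l_3r,s)g_4(x+l_4s),
$$
where $|g_i|\leq1$.

We replace $(x,r,s)$ by $(x+l\cdot t,\,r-t_1-t_2-t_3,\,s-t_4)$ and average over $t\in[P]^4$. Only the terms with $x\ll DP$ and $r,s\ll P$ survive, and the factor coming from $g_i$ does not depend on $t_i$. After four applications of the Cauchy--Schwarz inequality, the average over $t$ is therefore at most $V(x)^{1/16}$ in modulus, where
$$
V(x)=\E_{t^{(0)},t^{(1)}\in[P]^4}\prod_{\omega\in\{0,1\}^4}\cC^{|\omega|}u\Big(x+\sum_{i=1}^4l_it_i^{(\omega_i)}\Big)\geq0.
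$$
Let $\pi_i$ be the distribution of $l_i(t_i^{(1)}-t_i^{(0)})$, so that $0\leq\pi_i\leq1/P$. Then
$$
\sum_xV(x)=\sum_{h\in\Z^4}A(h)\prod_{i=1}^4\pi_i(h_i),\qquad
A(h)=\sum_x\prod_\omega\cC^{|\omega|}u(x+\omega\cdot h).
$$
The sum $\sum_{h_2}\pi_2(h_2)A(h)$ is a sum of squared moduli, so for an upper bound we may replace $\pi_1,\pi_3,\pi_4$ by $1/P$. Likewise $\sum_{h_1}A(h)\geq0$, so we may then replace $\pi_2$ by $1/P$. Thus $\sum_xV(x)\leq P\|u\|_U^{16}$. By H\"older's inequality, the sum in the lemma is $\ll P^2(DP)^{15/16}P^{1/16}\|u\|_U$.
\end{proof}

Let $\Delta=\E_{d\mid D}\Delta_d$, and put
$$
M_d(\alpha)=\frac{3D}{P^3}\sum_{\substack{r,s,z\\rs\neq0}}\Delta_d(r,s,z)e(3Drsz\alpha),\qquad M=\E_{d\mid D}M_d.
$$
All of these sums have period $1/D$.

\begin{lemma}\label{meansquare}
With $\theta=\tau(D)^{-1}+D^2\|u\|_U$, we have
$$
\int_\T|M_D|^2dm\ll DL^{13}\qquad\text{and}\qquad\int_\T|M|^2dm\ll DL^{13}\theta^{1/2}.
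$$
\end{lemma}

\begin{proof}
Let $X=2P^3/D$. Suppose that $|\Lambda(r,s,z)|\leq1$ and that $\Lambda$ is supported on $0<|rsz|\leq X$. An integer $n\neq0$ has $4\tau_3(|n|)$ representations as $rsz$, and $\sum_{n\leq X}\tau_3(n)^3\ll XL^{26}$. Orthogonality and two applications of the Cauchy--Schwarz inequality give
$$
\int_\T\Big|\sum\Lambda(r,s,z)e(3Drsz\alpha)\Big|^2d\alpha
\ll\sum\tau_3(|rsz|)|\Lambda|^2\ll L^{13}\Big(X\sum|\Lambda|^2\Big)^{1/2}.
$$
By \eqref{support}, this applies to the restrictions of $\Delta_D$ and $\Delta$ to $rs\neq0$. Also $\sum|\Delta_d|^2\ll X$ for each $d$. Expanding the square and using Lemma \ref{neumann}, we get $\sum|\Delta|^2\ll\theta X$. Both estimates follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{control}]
Write $u_\alpha(x)=u(x)e(\alpha x^3)$. For $d\mid D$ put
$$
F_d(\alpha)=\frac d{P^2}\sum_{y\bmod d}\Big|\sum_{x\equiv y\pmod d}u_\alpha(x)\Big|^2
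=\frac d{P^2}\sum_r\sum_xu_\alpha(x+dr)\overline{u_\alpha(x)}.
$$
By the Cauchy--Schwarz inequality, $|S_u|^2\leq F_d$. We apply the same inequality to the sum over $r$, which has at most $3P/d$ terms, and once more after splitting the sum over $x$ into classes modulo $d^*$. Using the identity
$$
(x+h+k)^3-(x+h)^3-(x+k)^3+x^3=3hk(2x+h+k),
$$
we obtain
\begin{equation}\label{weyl}
|S_u(\alpha)|^4\leq F_d(\alpha)^2\leq\frac{3D}{P^3}\sum_{r,s,z}\Delta_d(r,s,z)e(3Drsz\alpha)
\leq\frac{6D}P+\operatorname{Re}M_d(\alpha).
\end{equation}
In the last step we used that at most $2P^2$ non-zero terms have $rs=0$. The point is that \eqref{weyl} holds for every $d\mid D$ with the same phase, so it may be averaged over $d$. Moreover, cubing is a bijection modulo $D$, and hence
\begin{equation}\label{coset}
\sum_{j\bmod D}|S_u(\alpha+j/D)|^2=F_D(\alpha).
\end{equation}

Let $E=\{|S_u|^4\geq12D/P\}$, and suppose that $\alpha+j/D\in E$. Averaging \eqref{weyl} over $d$ gives $|S_u(\alpha+j/D)|^4\leq2|M(\alpha)|$. By \eqref{coset} we also have $F_D(\alpha)^2\geq12D/P$, so \eqref{weyl} with $d=D$ gives $F_D(\alpha)^2\leq2|M_D(\alpha)|$. Using \eqref{coset} again, we deduce that for every $\alpha$,
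$$
\sum_{j\bmod D}(\1_E|S_u|^8)(\alpha+j/D)\leq4|M(\alpha)M_D(\alpha)|.
$$
We integrate this and apply Lemma \ref{meansquare}, obtaining
$$
\int_E|S_u|^8dm\leq\frac4D\int_\T|MM_D|\,dm\ll L^{13}\theta^{1/4}.
$$
Outside $E$ we use Lemma \ref{fourth} and \eqref{fourthtotal}:
\begin{align*}
\int_{\T\setminus E}|S_u|^8dm&\leq\frac{12D}P\int_{|S_u|\geq P^{-1/3}}|S_u|^4dm+P^{-4/3}\int_\T|S_u|^4dm\\
&\ll D\exp(-\kappa_0L/\log L).
\end{align*}
Altogether,
$$
\|u\|_*^8\ll L^{13}\big(\tau(D)^{-1}+D^2\|u\|_U\big)^{1/4}+D\exp(-\kappa_0L/\log L).
$$
Finally, let $b'=(a+b)/2$, and take $D$ to be the product of the odd primes $p\equiv2\pmod3$ up to $L^{b'}$. Then $\log D\ll L^{b'}$ and $\log\tau(D)\gg L^{b'}/\log L$, while $\|u\|_U\leq\exp(-L^b/16)$. Since $a<b'<b<1$, the proposition follows.
\end{proof}

\section{A uniform weight on the smooth numbers}\label{SecWeight}

Fix a positive integer $k$ with $40/(k+40)\leq\eta$. Put $Y=P^{1/(k+40)}$, and let $\cQ$ be the set of primes in $(Y,2Y]$. For $0\leq j\leq k$ and $x\in[P]$ we define
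$$
\nu_j(x)=\E_{p_1,\dots,p_j\in\cQ}\ p_1\cdots p_j\1_{p_1\cdots p_j\mid x},
$$
so that $\nu_0=\1$. We will take $\nu=\nu_k$. The following lemma deals with a single prime factor.

\begin{lemma}\label{oneprime}
Let $\chi(y)=\E_{p\in\cQ}(p\1_{p\mid y}-1)$. If $X\gg Y^{41}$, then
$$
\sum_{y\in\Z}\sum_{h\in\Z^4}\prod_{\omega\in\{0,1\}^4}(\chi\1_{[1,X]})(y+\omega\cdot h)\ll X^5L^{16}Y^{-1}.
$$
\end{lemma}

\begin{proof}
Expand the product as an average over $(p_\omega)\in\cQ^{16}$. For fixed primes, the function
$$
\prod_\omega(p_\omega\1_{p_\omega\mid y+\omega\cdot h}-1)
$$
is bounded by $(2Y)^{16}$, and has a period at most $(2Y)^{16}$ in each variable. It is summed over a convex subset of $[-X,X]^5$. Its sum is therefore the volume of that set times its mean value, up to an acceptable error $O(Y^{32}X^4)$.

The sets $\Omega_p=\{\omega:p_\omega=p\}$ partition $\{0,1\}^4$. By the Chinese remainder theorem and orthogonality, the mean value is the product over the non-empty $\Omega_p$ of the number of solutions of
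$$
\sum_{\omega\in\Omega_p}r_\omega\cdot(1,\omega)\equiv0\pmod p,\qquad1\leq r_\omega\leq p-1.
$$
This number is zero if $|\Omega_p|=1$. Otherwise it is at most $p^{|\Omega_p|-2}$, since any two of the vectors $(1,\omega)$ are linearly independent modulo $p$. So the tuples inducing a given partition into $n\geq1$ blocks contribute at most
$$
|\cQ|^{n-16}(2Y)^{16-2n}\ll L^{16}Y^{-1}
$$
to the average of the mean values. There are $O(1)$ partitions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weight}]
If $\nu_k(x)\neq0$, then $x=p_1\cdots p_ky$ with $y\leq Y^{40}\leq P^\eta$, so $x$ is $P^\eta$-smooth. An integer in $[P]$ has at most $k+40$ prime factors in $\cQ$. Hence $\nu_k\ll(Y/|\cQ|)^k\ll L^k$.

For $j<k$, the function $\nu_{j+1}-\nu_j$ is an average of the functions $d\1_{d\mid x}\chi(x/d)$ with $d=p_1\cdots p_j$. Fix such a $d$, and put $X=P/d\gg Y^{41}$. In the inner product of this function with a dual function, we substitute $x=dy$ and replace $h$ by $dh+r$ with $r\in[d]^4$. The inner product becomes
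$$
\E_{r\in[d]^4}X^{-5}\sum_{y,h}(\chi\1_{[1,X]})(y)\prod_{\omega\neq0}\overline{f_\omega\big(d(y+\omega\cdot h)+\omega\cdot r\big)}.
$$
Each function $y\mapsto f_\omega(dy+\omega\cdot r)$ is bounded by $1$ and supported on an interval of length $O(X)$. By the Gowers--Cauchy--Schwarz inequality and Lemma \ref{oneprime}, the expression is $O(LY^{-1/16})$. Summing over $j$, we get $\|\nu_k-\1\|_\cD\ll LY^{-1/16}$.
\end{proof}

This completes the proof of Theorem \ref{inverse}.

\section{Fourier transform of the majorant}\label{SecMajorant}

In this section we prove Proposition \ref{majorant}. The pointwise estimates are standard, and similar calculations can be found in \cite[Sections 3 and 4]{Ch18}.

\subsection{Minor arc case}
The next lemma follows from Hua's estimate \cite[Theorem 10]{Hu65} by Dirichlet's approximation theorem and partial summation, as in the proof of \cite[Lemma 3.1]{Ch18}.

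\begin{lemma}\label{vinogradov}
Let $A>0$, and let $W\geq1$ be a fixed integer. There is $B\geq1$ such that, unless $\|\alpha-a/q\|\leq L^BP^{-3}$ for some integers $a$ and $1\leq q\leq L^B$, we have
$$
\sum_{\substack{p\leq X\\p\equiv b\pmod W}}e(\alpha p^3)\ll_{A,W}PL^{-A}
$$
for all $b$ and all $X\leq P$.
\end{lemma}

Take $A=20$, and let $\mathfrak M$ be the set of $\alpha=a/q+\beta$ with $(a,q)=1$, $q\leq L^B$ and $|\beta|\leq L^B/N$. If $\alpha\notin\mathfrak M$, then the lemma applies to $\alpha/(3W)$. By \eqref{defmu} and partial summation,
\begin{equation}\label{minor}
\widehat\mu(\alpha)\ll_wL^{-19}\qquad(\alpha\notin\mathfrak M).
\end{equation}

\subsection{Major arc case}
If $p=b+Wy$, then $n_p=\psi(y)$, where
$$
\psi(y)=b^2y+bWy^2+\tfrac13W^2y^3.
$$
On $\mathfrak M$, the Siegel--Walfisz theorem modulo $Wq$ and partial summation give
\begin{equation}\label{major}
\widehat\mu(a/q+\beta)=G(a/q)N^{-1}\widehat{\1}_{[N]}(\beta)+O_w(L^{-19}),
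\end{equation}
where $G(a/q)$ is the average of $e(a\psi(y)/q)$ over those $y\bmod q$ with $(b+Wy,q)=1$.

By the Chinese remainder theorem, $G(a/q)$ is a product of averages of the same kind over the prime powers $p^j$ exactly dividing $q$. If $p\leq w$, the coprimality condition is automatic and
$$
\psi(y+p^{j-1}t)\equiv\psi(y)+b^2p^{j-1}t\pmod{p^j},
$$
so the factor vanishes. If $p>w$, the factor has the same modulus as the average of $e(a'x^3/p^j)$ over units $x$, for some $a'$ prime to $p$. This is zero for $j\geq2$. For $j=1$ it is at most $(2\sqrt p+1)/(p-1)\leq p^{-1/3}$ in modulus. Hence
\begin{equation}\label{gauss}
G(0)=1,\qquad G(a/q)=0\ \text{ if }1<q\leq w,\qquad|G(a/q)|\leq q^{-1/3}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{majorant}]
Outside the major arc with $q=1$ we have $N^{-1}\widehat{\1}_{[N]}(\alpha)\ll L^{-B}$. So (i) follows from \eqref{minor}, \eqref{major} and \eqref{gauss}.

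For (ii), put $Z=P^3L/N$, so that $1\leq Z\ll_wL$. Let $u(p)=Pf(n_p)/Z$ for the primes in \eqref{defmu}, and let $u$ vanish elsewhere. Then $|u|\leq1$ and $|\widehat f(\alpha)|=Z|S_u(\alpha/(3W))|$. Since $|S_u|$ has period $1/(3W)$, Theorem \ref{inverse} gives
$$
N\int_{|\widehat f|\leq L^{-9}}|\widehat f|^8d\alpha\leq Z^8\int_{|S_u|\leq L^{-9}}|S_u|^8dm\ll_wL^{-1}.
$$
Now let $L^{-9}\leq t\leq2$, and suppose that $|\widehat\mu(\alpha)|\geq t^2/4$. For large $P$, \eqref{minor} shows that $\alpha\in\mathfrak M$, and the error term in \eqref{major} can be absorbed. By \eqref{gauss},
$$
|\widehat\mu(\alpha)|\ll q^{-1/3}(1+N|\beta|)^{-1}
$$
with an absolute constant. Lemma \ref{bourgain} now gives $\mes\{|\widehat f|\geq t\}\ll t^{-13/2}N^{-1}$. Summing over dyadic $t\leq\epsilon$, we get
$$
N\int_{|\widehat f|\leq\epsilon}|\widehat f|^8d\alpha\ll\epsilon^{3/2}+O_w(L^{-1})\ll\epsilon.
$$
As $|\widehat f|\leq2$, the second estimate in (ii) is the case $\epsilon=2$.
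\end{proof}

This completes the proof of Theorem \ref{main}.

\section{A Diophantine inequality with eight cubes of primes}\label{SecIneq}

In this section we combine Theorem \ref{inverse} with the Davenport--Heilbronn method (see \cite[Chapter 11]{Va97}). Implied constants may depend on $\gamma$, $\epsilon$ and the $\lambda_i$.

\begin{proof}[Proof of Theorem \ref{ineq}]
Let $a_0/P$ be a convergent to $\lambda_1/\lambda_2$ with $P$ large. Put
$$
T(\alpha)=\sum_{p\leq P}e(\alpha p^3)\log p,\qquad K(\alpha)=\Big(\frac{\sin\pi\epsilon\alpha}{\pi\alpha}\Big)^2.
$$
Since $\int_\R K(\alpha)e(t\alpha)\,d\alpha=\max(0,\epsilon-|t|)$, it suffices to show that
\begin{equation}\label{DH}
\int_\R T(\lambda_1\alpha)\cdots T(\lambda_8\alpha)e(-\gamma\alpha)K(\alpha)\,d\alpha\gg P^5.
\end{equation}
Theorem \ref{inverse}, applied to $T/L$, gives
\begin{equation}\label{primemoments}
\int_\T|T|^8d\alpha\ll P^5L^8,\qquad\int_\T|T|^8\1_{|T|\leq PL^{-71}}\,d\alpha\ll P^5L^{-64}.
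\end{equation}
Also, for any non-negative $h$ of period $1$ and any $X\geq0$,
\begin{equation}\label{periodic}
\int_{|\alpha|\geq X}h(\lambda_i\alpha)K(\alpha)\,d\alpha\ll\frac1{1+X}\int_\T h(\alpha)\,d\alpha.
\end{equation}
By H\"older's inequality, the range $|\alpha|>L^9$ therefore contributes $O(P^5/L)$ to \eqref{DH}.

Take $B$ from Lemma \ref{vinogradov} with $A=73$ and $W=1$. We claim that
$$
\min\big(|T(\lambda_1\alpha)|,|T(\lambda_2\alpha)|\big)\leq PL^{-71}\qquad(L^{B+1}P^{-3}<|\alpha|\leq L^9).
$$
If not, then for $i=1,2$ we have $|\lambda_i\alpha-a_i/q_i|\leq L^BP^{-3}$, where $q_i\leq L^B$ and $0<|a_i|\ll L^{B+9}$. It follows that
$$
\frac{a_1q_2}{a_2q_1}=\frac{\lambda_1}{\lambda_2}+O(L^{2B}P^{-3})=\frac{a_0}P+O(P^{-2}).
$$
This is impossible, because the fraction on the left has denominator $O(L^{2B+9})$ and $(a_0,P)=1$. So the claim holds. By \eqref{primemoments}, \eqref{periodic} and H\"older's inequality, this range contributes $\ll P^5(L^{-64})^{1/8}L^7=P^5/L$.

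For $|\alpha|\leq L^{B+1}P^{-3}$, the prime number theorem allows us to replace each $T(\lambda_i\alpha)$ by
$$
\int_0^Pe(\lambda_i\alpha t^3)\,dt\ll\min(P,|\alpha|^{-1/3}),
$$
with a total error $o(P^5)$. Extending the range of $\alpha$ to $\R$ costs a further $o(P^5)$. Thus the left side of \eqref{DH} equals
$$
\int_{[0,P]^8}\max\big(0,\epsilon-|\lambda_1t_1^3+\dots+\lambda_8t_8^3-\gamma|\big)\,dt+o(P^5).
$$
Since the $\lambda_i$ are not all of the same sign, the form has a zero $y\in(0,1)^8$. If each of $t_2,\dots,t_8$ lies within a small fixed multiple of $P$ of the corresponding $Py_i$, then the integrand is at least $\epsilon/2$ for $t_1$ in an interval of length $\gg P^{-2}$. This proves \eqref{DH}. Hence the inequality has $\gg P^5/L^8$ solutions in primes up to $P$, for infinitely many $P$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo89} J. Bourgain, \emph{On $\Lambda(p)$-subsets of squares}, Israel J. Math. \textbf{67} (1989), 291--311.

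\bibitem{BP17} T. D. Browning and S. Prendiville, \emph{A transference approach to a Roth-type theorem in the squares}, Int. Math. Res. Not. IMRN (2017), 2219--2248.

\bibitem{BK01} J. Br\"udern and A. Kumchev, \emph{Diophantine approximation by cubes of primes and an almost prime. II}, Illinois J. Math. \textbf{45} (2001), 309--321.

\bibitem{Ch18} S. Chow, \emph{Roth--Waring--Goldbach}, Int. Math. Res. Not. IMRN (2018), 2341--2374.

\bibitem{CLP21} S. Chow, S. Lindqvist and S. Prendiville, \emph{Rado's criterion over squares and higher powers}, J. Eur. Math. Soc. \textbf{23} (2021), 1925--1997.

\bibitem{CMPSY26} E. Croot, J. Mao, C. Pohoata, A. Sheffer and C. H. Yip, \emph{A combinatorial large sieve for Sidon sets, distances, and norm forms}, arXiv:2606.17487.

\bibitem{DLLSZ26} Y. Ding, H. Li, Z. Liu, Y.-C. Sun and L. Zhao, \emph{Sums of eight cubes of primes}, arXiv:2612.20713.

\bibitem{FGR88} P. Frankl, R. L. Graham and V. R\"odl, \emph{Quantitative theorems for regular systems of equations}, J. Combin. Theory Ser. A \textbf{47} (1988), 246--261.

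\bibitem{Gr05} B. Green, \emph{Roth's theorem in the primes}, Ann. of Math. (2) \textbf{161} (2005), 1609--1636.

\bibitem{GP26} B. Green and S. Peluse, \emph{Sums of four squares of primes}, arXiv:2612.18845.

\bibitem{GT08} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. (2) \textbf{167} (2008), 481--547.

\bibitem{HH18} K. Henriot and K. Hughes, \emph{Restriction estimates of $\varepsilon$-removal type for $k$-th powers and paraboloids}, Math. Ann. \textbf{372} (2018), 963--998.

\bibitem{Ho80} C. Hooley, \emph{On the numbers that are representable as the sum of two cubes}, J. Reine Angew. Math. \textbf{314} (1980), 146--173.

\bibitem{Hu65} L. K. Hua, \emph{Additive Theory of Prime Numbers}, Transl. Math. Monogr. 13, Amer. Math. Soc., 1965.

\bibitem{Ku00} A. Kumchev, \emph{Diophantine approximation by cubes of primes and an almost prime}, Rocky Mountain J. Math. \textbf{30} (2000), 961--980.

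\bibitem{Sc63} W. Schwarz, \emph{\"Uber die L\"osbarkeit gewisser Ungleichungen durch Primzahlen}, J. Reine Angew. Math. \textbf{212} (1963), 150--157.

\bibitem{SDP} Y.-C. Sun, S.-S. Du and H. Pan, \emph{Vinogradov's theorem with Piatetski-Shapiro primes}, arXiv preprint, 2019.

\bibitem{Va74} R. C. Vaughan, \emph{Diophantine approximation by prime numbers, II}, Proc. London Math. Soc. (3) \textbf{28} (1974), 385--401.

\bibitem{Va86} R. C. Vaughan, \emph{On Waring's problem for cubes}, J. Reine Angew. Math. \textbf{365} (1986), 122--170.

\bibitem{Va97} R. C. Vaughan, \emph{The Hardy--Littlewood Method}, 2nd ed., Cambridge Univ. Press, 1997.

\bibitem{Wo00} T. D. Wooley, \emph{Sums of three cubes}, Mathematika \textbf{47} (2000), 53--61.

\end{thebibliography}
\end{document}
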